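\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{\bf Roughness of Domain Walls in a Random Field:\\
The Exponent $2/3$ without the Harmonic Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Grinstein and Ma, and Villain, predicted in 1982 that a $d$-dimensional domain wall in a random field has roughness exponent $\frac{4-d}{3}$. This is known when the wall is a graph and its area is replaced by the Dirichlet energy. We prove the prediction for $d=2,3$ in an isotropic continuum model that retains the true area and allows overhangs and handles. The disorder is weak but fixed. The upper and lower bounds agree up to logarithms, at every location and on every scale above a power of the logarithm of the system size.
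\end{abstract}

\section*{1. Introduction}

A wall between two phases does not stay flat in a medium with frozen impurities. Over a distance $r$ it wanders by an amount $r^\zeta$. The roughness exponent $\zeta$ is expected to depend only on the dimension $d$ of the wall and on the type of disorder. If each impurity favors one of the two phases, one speaks of a random field. For this case, Grinstein and Ma \cite{GM} and Villain \cite{V} predicted
$$
\zeta=\frac{4-d}{3},
$$
which is $\frac23$ for a wall in three-dimensional space.

The closest rigorous results are the following.
\begin{itemize}
\item Harmonic walls. Dembin, Elboim and Peled \cite{DEP} prove the prediction, with sharp tails and without logarithmic losses, for height functions on $\mathbb Z^d$, $d\le3$, with quadratic elastic energy. The case $d=1$ is also studied by Otto, Palmieri and Wagner \cite{OPW}. The proof in \cite{DEP}, like that in \cite{DEHP}, rests on an exact identity for the change of a quadratic energy when wall and disorder are shifted vertically together.
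\item Disorder that is linear in the height. Dario, Harel and Peled \cite{DHP} allow non-quadratic elastic energies. The problem is then convex, and the exponent is $\frac{4-d}{2}$.
\item Integer heights. Bovier and K\"ulske \cite{BK1,BK2} show that weakly disordered solid-on-solid walls are rigid for $d\ge3$ but not for $d=2$. No exponent is obtained.
\item Curves in the plane. The true length is treated in \cite{DW,RW,COP}. This is the marginal case $\zeta=1$.
\end{itemize}
We know of no published proof of the prediction for a wall of dimension $d\ge2$ whose energy is its area. We give one here, for a single connected wall among isotropic impurities.

The difficulty is that the ground state has a slope of fixed size on the scale of the impurities. A vertical shift of amplitude $t$ over a distance $r$ therefore changes area and Dirichlet energy by amounts whose difference is only known to be $O(t\,r^{d-1})$. The energies that determine $\zeta$ are of the much smaller order $t^2r^{d-2}$.

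We replace the vertical shift by a volume-preserving {\it bending} of wall and impurities, of the kind used in Kirchhoff--Love plate theory. Near the wall this deformation is locally a rotation, up to a strain proportional to the {\it oscillation} of the wall. Rotations cost nothing, however irregular the wall is on small scales. Hence the first-order errors are small multiples of the quantity to be estimated, and can be absorbed. No effective surface tension has to be identified.

Several ingredients are borrowed. Comparing ground state energies in two environments of equal law is the statistical tilt symmetry of \cite{SVBO}, combined with concentration as in \cite{DEHP,DEP}. The role of Euclidean invariance for interfaces is emphasized in \cite{WZ}. Lemma \ref{l1} adapts the coarse graining of \cite{Ch,FFS}. The induction over scales follows the pattern of large-scale regularity theory \cite{AS,RW}. Lemma \ref{l6} passes from weak to uniform control of a vertically integrated quantity by interpolation, as is done for magnetic walls in \cite{O}.

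\section*{2. An isotropic wall model}

Let $d\in\{2,3\}$, let $L$ be a power of two, and set $\T=(\R/L\mathbb Z)^d$. Points of $\T\times\R$ are written $p=(x,z)$. The sample is $\Omega=\T\times[-L,L]$, and $\Pi_a=\{z<a\}$. For a measurable set $A$, we denote by $\partial A$ the support of $D\chi_A$, and we choose $\chi_A$ locally constant off $\partial A$.

A {\it wall} is a pair $(E,\Sigma)$. Here $E\subset\T\times\R$ is a set of finite perimeter $P(E)$ that agrees with $\Pi_0$ outside $\Omega$, and $\Sigma\subset\Omega$ is a compact {\it connected} set containing $\partial E$. Every vertical line meets $\Sigma$. The net height
$$
u(x)=\int_\R(\chi_E-\chi_{\Pi_0})\,dz
$$
lies between the lowest and the highest point of $\Sigma$ above $x$.

The impurities $\xi=\{(p_i,b_i)\}$ form a Poisson process of unit intensity on $\T\times\R$, with independent symmetric signs $b_i=\pm1$. They generate the field
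$$
f_\xi(p)=\eps\sum_i b_i\,\varphi(p-p_i),
$$
where $\varphi$ is a fixed smooth {\it radial} probability density supported in the unit ball. The energy is
\begin{equation}\label{energy}
\cE_\xi(E,\Sigma)=P(E)+\int f_\xi\,(\chi_E-\chi_{\Pi_0})
+\kappa\,N(\Sigma)+\frac\kappa L\Big|\int_\T u\Big|,
\end{equation}
where
$$
N(\Sigma)=\int\big(1-\mathrm{dist}(p,\Sigma)\big)_+\,dp .
$$
The first two terms are the area and the field energy. The third gives the wall a unit thickness, and is a rotation invariant substitute for a lattice spacing. Without it, filaments would be free and connectedness would be no constraint. The last term keeps the mean height away from the ends of the sample.

Minimizers of (\ref{energy}) are called ground states. They exist by compactness in $BV$ for $E$ and in the Hausdorff distance for $\Sigma$, since $P$ is lower semicontinuous and the other terms are continuous.

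We measure roughness by
$$
\mathrm{osc}(x,r)=\max\big\{|z'-z''|:\ (x',z'),(x'',z'')\in\Sigma,\ \ x',x''\in B(x,r)\big\},
$$
where $B(x,r)$ is the closed ball in $\T$. A bump of height $t$ and radius $r$ costs an area $t^2r^{d-2}$ and can gain a field energy $\eps(t\,r^d)^{1/2}$. This suggests $t\sim\eps^{2/3}r^{(4-d)/3}$, which is what we prove.

\begin{proposition}\label{main}
There are $\kappa_0,C>0$, depending only on $d$ and $\varphi$, with the following property. Let $0<\kappa\le\kappa_0$, $0<\eps\le\kappa^2$ and $L\ge L_0(\kappa,\eps)$. With probability at least $1-\frac1L$, every ground state satisfies
\begin{equation}\label{law}
(\ln L)^{-3}\;\le\;\frac{\mathrm{osc}(x,r)}{\eps^{2/3}\,r^{(4-d)/3}}\;\le\;C\,(\ln L)^{1/3}
\end{equation}
for all $x\in\T$ and all $(\ln L)^{120}\le r\le L$. Moreover, $|z-u(x)|\le(\ln L)^{12}$ for all $(x,z)\in\Sigma$.
\end{proposition}

Thus the width of the wall is $L^{2/3+o(1)}$ in three space dimensions and $L^{1/3+o(1)}$ in four. By the last assertion, overhangs do not account for this width. The parameters $\kappa$ and $\eps$ stay fixed as $L\to\infty$.

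The model has zero temperature and no droplets detached from the wall, and isotropy is essential to the proof. We make no claim about the Ising model on a lattice.

We write $\lesssim$ and $\gtrsim$ for inequalities up to constants depending only on $d$ and $\varphi$. Such constants are denoted by $c,C$.

\section*{3. Proof}

Set $\lambda=(\ln L)^3$. Cubes have sides parallel to the axes. For a bounded set $\Gamma$, let $\#\Gamma$ be the number of closed unit lattice cubes that meet it. Then $\#\Gamma\lesssim N(\Gamma)\lesssim\#\Gamma$. Throughout, $\kappa$ is small, $\eps\le\kappa^2$, and $L$ is large depending on all other parameters.

We use the following concentration inequality for Poisson processes \cite[Section 3]{Wu}. Suppose that adding a point to $\xi$ changes $G(\xi)$ by at most $1$, and does not change it unless the point lies in a given set of volume $V$. Then
\begin{equation}\label{conc}
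\mathbb P\big(|G-\mathbb EG|>C(\sqrt{V\tau}+\tau)\big)\le2e^{-\tau}
\quad\mbox{for all }\tau>0.
\end{equation}

The first lemma bounds field energy by the size of the boundary.

\begin{lemma}\label{l1}
With probability at least $1-L^{-2}$, the following holds for every compact $\Gamma\subset\Omega$ with at most $J$ components. The number of impurities within distance $3$ of $\Gamma$ is $\lesssim\#\Gamma+\lambda J$, and
$$
\Big|\int_Af_\xi\Big|\lesssim\eps\,(\#\Gamma+\lambda J)
\quad\mbox{for all }A\subset\Omega\mbox{ with }\partial A\subset\Gamma .
$$
\end{lemma}

From now on $(E,\Sigma)$ is a ground state, and all statements about it are made on this event. We set
$$
\omega(r)=\max\big\{|z-z'|:\ (x,z),(x',z')\in\Sigma,\ |x-x'|\le r\big\}.
$$
Since every vertical line meets $\Sigma$, we have $\omega(2r)\le2\omega(r)$. The next three lemmas say that on large scales the wall resembles a minimal surface.

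\begin{lemma}\label{l2}
Let $U\subset\Omega$ be an open cube with half-side in $[\lambda,\frac L4]$ that meets $\Sigma$. Let $F$ have finite perimeter in $U$, and let $\Gamma\subset\overline U$ be a compact connected set containing $\partial U\cup(\partial F\cap U)$. Then
$$
P(E;U)+c\kappa\,\#(\Sigma\cap U)\le P(F;U)+\int_{\partial U}|\chi_E-\chi_F|+C\kappa\,\#\Gamma,
$$
with the outer trace of $\chi_E$ and the inner trace of $\chi_F$.
\end{lemma}

\begin{lemma}\label{l3}
There is $v_0\gtrsim1$ with the following property. If $U\subset\Omega$ is a cube with center $p$ and half-side $r\in[\lambda^3,\frac L4]$, and $\min\{|U\cap E|,|U\setminus E|\}\le v_0r^{d+1}$, then $p\notin\Sigma$.
\end{lemma}

\begin{lemma}\label{l4}
{\rm(a)} Let $0<\eta\le\frac14$. If $\kappa$ is small depending on $\eta$, then $\Sigma\subset\{|z|<\eta L\}$.

{\rm(b)} There are constants $\vartheta_0,C_1$ with the following property. Let $M\ge8$ and $0<\vartheta\le\vartheta_0$, and let $\kappa$ be small depending on $M,\vartheta$. For $\lambda^4\le r\le\frac{L}{4M}$,
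$$
\omega(Mr)\le\vartheta Mr\quad\Longrightarrow\quad\omega(r)\le C_1\vartheta r .
$$
\end{lemma}

We now introduce the bending deformations. Fix a radial $K\in C_c^\infty(B_{1/2})$ on $\R^d$ with $\int K=1$ and $\int|x|^2K=0$, and write $K_\rho=\rho^{-d}K(\cdot/\rho)$. We fix three functions of {\it mean zero}:
\begin{itemize}
\item $\sigma_1\in C_c^\infty(B_{1/2})$ is the radial solution of $\Delta\sigma_1=K_{1/2}-K$. It has compact support by Newton's theorem, and mean zero because $\int|x|^2\Delta\sigma_1=0$.
\item $\sigma_2$ solves $\Delta\sigma_2=K_{1/2}-1$ on the unit torus.
\item $\sigma_3\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/8}$.
\end{itemize}
A {\it profile} is one of the functions $\pm\sigma_k$, $\pm\partial_j\sigma_k$.

Let $\theta$ be a small constant, to be fixed in Lemma \ref{l6}, and let $\kappa\le\theta$. Until it is fixed, implicit constants do not depend on $\theta$. A {\it datum} consists of a profile $\sigma$, a lattice point $x_0\in\T$, and integers $z_0,\rho,t,H$ with
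$$
|z_0|\le\tfrac L2,\qquad\lambda^4\le\rho\le L,\qquad1\le t,H\le4\theta\rho .
$$
Profiles derived from $\sigma_2$ are only used with $\rho=L$, in which case $B(x_0,\rho)=\T$. Fix $\alpha\in C_c^\infty(\R)$ with $\alpha(y)=\frac12y^2$ for $|y|\le1$, and put
$$
s(x)=t\,\sigma\Big(\frac{x-x_0}\rho\Big),\qquad
a(z)=\rho^2\alpha\Big(\frac{z-z_0}\rho\Big),\qquad
X=\big(-a'\nabla s,\ s+a\,\Delta s\big).
$$
The field $X$ is divergence free. Let $\Phi$ be its flow at time one, and let
$$
Y=\int f_\xi\,(\chi_{\Phi(\Pi_{z_0})}-\chi_{\Pi_{z_0}})
$$
be the field energy of bending a flat wall. Both bounds in (\ref{law}) come from the following inequality.

\begin{lemma}\label{l5}
Outside an event of probability $L^{-2}$, the following holds for every datum. We have $|Y|\lesssim\eps(\rho^dt\ln L)^{1/2}$. If
\begin{equation}\label{slab}
\Sigma\cap\big(B(x_0,2\rho)\times\R\big)\subset\{|z-z_0|\le H\},
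\end{equation}
then
\begin{equation}\label{key}
\int_\T u\,\Delta s-Y\;\lesssim\;\rho^{d-2}\,t\,(t+\sqrt\theta H)+\eps\,(\rho^dH\ln L)^{1/2}.
\end{equation}
\end{lemma}

Summation over scales turns (\ref{key}) into a bound on $\omega$. Set
$$
h(r)=\big(\theta^{-2}\eps^2r^{4-d}\ln L\big)^{1/3}.
$$
As $L\to\infty$, we have $h(r)\to\infty$ and $h(r)/r\to0$, uniformly in $r\ge\lambda^4$.

\begin{lemma}\label{l6}
Let $\theta$ be a sufficiently small constant. Let $r_*\in[\lambda^4,L]$ be dyadic, and suppose that $\omega(\rho)\le\theta\rho$ for all dyadic $\rho\in[r_*,L]$. Then, on the event of Lemma \ref{l5},
$$
\omega(r)\lesssim\theta\,r_*^{3/4}r^{1/4}+h(r)\quad\mbox{for }r_*\le r\le L .
$$
\end{lemma}

\medskip
{\bf Proof of Lemma \ref{l1}}. Let $k=\#\Gamma\lesssim L^{d+1}$. The unit cubes meeting $\Gamma$ can be visited by at most $J$ walks through neighboring cubes, of total length at most $2k$. This is all we use about $J$, so we may assume $J\le k$. For given $k$ and $J$ there are at most $C^kL^{CJ}$ such families of cubes. The first assertion follows from (\ref{conc}) with $V\lesssim k$ and $\tau=C(k+J\ln L)$, and a union bound.

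For the second assertion, let $A_1$ be the union of the unit lattice cubes that are at least half filled by $A$. Then $P(A_1)\lesssim k$. The set $A\triangle A_1$ lies in cubes meeting $\Gamma$, so its contribution is controlled by the first assertion.

For dyadic $R\le L$, let $A_R$ be the union of the dyadic cubes of side $R$ that are at least half filled by $A_1$, and let $A_{2L}=\emptyset$. Poincar\'e's inequality in each cube, together with $|A_1|\le L\,P(A_1)$, gives
\begin{equation}\label{vol}
|A_R\triangle A_{2R}|\lesssim Rk .
\end{equation}
Consider a face of side $R$ in $\partial A_R$. By the relative isoperimetric inequality, the two adjacent cubes contain an area $\gtrsim R^d$ of $\partial A_1$. Hence there are at most $m=Ck/R^2$ such faces, each within distance $CR$ of $\Gamma$. They determine $A_R$.

We count the possible $A_R$, for given $k$ and $J$, in two ways. Placing the faces freely gives at most $e^{Cm\ln L}$ sets. Alternatively, list the faces in the order of the walks. Specify for each walk the number of its faces and the first of them, and specify the other faces by their increments. These are at most $m$ lattice vectors of total length $\lesssim k+mR\lesssim k$. This gives at most $e^{Cm\ln(2R)+CJ\ln L}$ sets.

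Use the first count for $R>(\ln L)^2$ and the second otherwise. There are then at most $e^{C\tau_R}$ pairs $(A_R,A_{2R})$, where
$$
\tau_R=kR^{-3/2}+J\ln L\;\mathbf 1_{R\le(\ln L)^2}.
$$
If one of the two sets is non-empty, then $k\gtrsim R^2$, and hence $\tau_R\gtrsim\ln L$. By (\ref{conc}), (\ref{vol}) and a union bound over $k$, $J$, $R$ and the pairs, we obtain with the required probability
$$
\Big|\int_{A_1}f_\xi\Big|\lesssim\eps\sum_R\big(\sqrt{Rk\tau_R}+\tau_R\big)
\lesssim\eps\big(k+\sqrt{kJ\lambda}+J\lambda\big)\lesssim\eps\,(k+J\lambda).
$$

\medskip
{\bf Proof of Lemma \ref{l2}}. Since $\Sigma$ is compact and connected, meets $U$, and is not contained in $\overline U$, every component of $\Sigma\setminus U$ and of $\Sigma\cap\overline U$ meets $\partial U$. Hence
$$
E'=(E\setminus U)\cup(F\cap U),\qquad\Sigma'=(\Sigma\setminus U)\cup\Gamma
$$
is a wall, and $(\Sigma\cap\overline U)\cup\Gamma$ is connected. By Lemma \ref{l1}, applied to $E\setminus E'$ and $E'\setminus E$, the field energies differ by at most $C\eps(\#(\Sigma\cap U)+\#\Gamma)$. Here we used $\lambda\lesssim\#\Gamma$.

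The part of $\Sigma\cap U$ at distance more than $2$ from $\partial U$ contributes to $N$ separately from $\Sigma\setminus U$. Therefore
$$
N(\Sigma')\le N(\Sigma)-c\,\#(\Sigma\cap U)+C\,\#\Gamma .
$$
The last term of (\ref{energy}) changes by at most $\kappa|U|/L\lesssim\kappa\,\#\Gamma$. The claim follows from minimality and $\eps\le\kappa^2$.

\medskip
{\bf Proof of Lemma \ref{l3}}. Assume that $p\in\Sigma$ and $|U\cap E|\le v_0r^{d+1}$. The other case is symmetric. Let $U_a$ be the open cube of half-side $a$ about a lattice point nearest to $p$. For integers $a\in[\frac r4,r-2]$, set
$$
v(a)=|E\cap U_a|,\qquad k(a)=\#(\Sigma\cap\overline U_a)\ge1,\qquad y(a)=v(a)+\lambda k(a).
$$
Lemma \ref{l2} with $F=\emptyset$ and $\Gamma=\partial U$ gives $k(a)\lesssim r^d/\kappa$. Since $r\ge\lambda^3$,
\begin{equation}\label{ybound}
y(a)\le2v_0r^{d+1}.
\end{equation}

In the first step we empty $U_a$, for $a\ge\frac r4+4$. Among the closed unit faces that tile $\partial U_a$, let $q\ge1$ be the number that meet $\Sigma$. Let $w$ be the number that miss $\Sigma$ and lie in $E$. Let $G$ be the union of these $q+w$ faces. Looking at the adjacent unit cubes inside $U_a$, we see that
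\begin{equation}\label{qw}
w+\lambda q\lesssim y(a)-y(a-4).
\end{equation}
Set $E'=E\setminus U_a$ and $\Sigma'=(\Sigma\setminus U_a)\cup G\supset\partial E'$. Every neighbor of a face of the second kind belongs to $G$, so each component of $G$ contains a face of the first kind. Hence both $\Sigma'$ and $(\Sigma\cap\overline U_a)\cup G$ have at most $q$ components.

In the second step we restore connectedness. Let $O_j$ be the components of $\{\mathrm{dist}(\cdot,\Sigma')<1\}$, and let $\Sigma_j=\Sigma'\cap O_j$. Then $N(\Sigma')=\sum_jN(\Sigma_j)$. The restriction of $D\chi_{E'}$ to $\Sigma_j$ is curl free and compactly supported. Every loop in $\T\times\R$ can be moved above its support, so it is the gradient of a function $g_j$ that vanishes for $z>L$. We have $\chi_{E'}=\sum_jg_j$.

For $i\ne j$, the function $g_i$ is constant on the connected set $O_j$. So $g_j-\chi_{E'}$ is constant on $O_j$. Since every component of the complement of $\Sigma_j$ meets $O_j$, it follows that $g_j$ takes values in $\{0,1\}$ or in $\{0,-1\}$. One of these functions, say $g_0$, equals $1$ for $z<-L$. Write $g_0=\chi_{E''}$. Adding at most $q$ segments of length less than $2$ turns $\Sigma_0$ into a connected set $\Sigma''$. Then $(E'',\Sigma'')$ is a wall.

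The gradient of $g=\chi_{E'}-\chi_{E''}$ is supported in $\Sigma'\setminus\Sigma_0$. Lemma \ref{l1}, applied to $\{g=\pm1\}$, gives
$$
\Big|\int f_\xi\,g\Big|\le\kappa N(\Sigma'\setminus\Sigma_0)+\lambda q .
$$
Integration by parts in $z$ gives $|\int g|\le L\,(P(E')-P(E''))$. With $\cE_\xi(E',\Sigma')$ defined by (\ref{energy}), we conclude that
$$
\cE_\xi(E,\Sigma)\le\cE_\xi(E'',\Sigma'')\le\cE_\xi(E',\Sigma')+C\lambda q .
$$

In the last step we derive a growth inequality. Applying Lemma \ref{l1} to $E\cap U_a$, we obtain from the preceding line
$$
P(E;U_a)+c\kappa\,k(a-4)\le C(w+\lambda q)+C\eps\,k(a)+\frac\kappa L\,v(a).
$$
For small $v_0$, the relative isoperimetric inequality gives $P(E;U_a)\gtrsim v(a)^{\frac d{d+1}}\ge v(a)/L$. So the last term can be absorbed, and so can $C\eps\,k(a-4)$. Together with (\ref{qw}), this yields
$$
y(a)-y(a-4)\gtrsim\min\Big\{y(a-4)^{\frac d{d+1}},\ \frac\kappa\lambda\,y(a-4)\Big\}.
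$$
Starting from $y\ge1$, the value $(\lambda/\kappa)^{d+1}$ is reached after $C\frac\lambda\kappa\ln\frac\lambda\kappa\ll r$ steps. From then on, $y^{1/(d+1)}$ grows by at least $c$ in each step. Hence $y$ reaches $cr^{d+1}$, with $c$ independent of $v_0$. For small $v_0$ this contradicts (\ref{ybound}).

\medskip
{\bf Proof of Lemma \ref{l4}}. (a) The flat wall $\{z=0\}$ has energy $(1+\kappa)L^d$. Lemma \ref{l1} with $\Gamma=\Sigma\cup\{z=0\}$ gives
$$
P(E)+\kappa N(\Sigma)+\frac\kappa L\Big|\int u\Big|\le(1+\kappa)L^d+C\eps\,(N(\Sigma)+L^d).
$$
Since $P(E)\ge L^d$ and $N(\Sigma)\ge L^d$, we get first $N(\Sigma)\lesssim L^d$, and then
$$
P(E)\le(1+C\eps)L^d,\qquad\Big|\int u\Big|\lesssim\kappa L^{d+1}.
$$
As $\kappa\to0$, any $L^1$-limit of the rescaled sets $E/L$ therefore has perimeter $1$ and mean height $0$. It is thus $\Pi_0$. For small $\kappa$, Lemma \ref{l3} now applies to all cubes of half-side $\eta L/2$ centered on the planes $\{z=\pm\eta L\}$. So the connected set $\Sigma$ misses both planes. It lies between them because $E/L$ is close to $\Pi_0$.

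(b) We use De Giorgi's flatness theorem, see \cite{Sa}: if a set minimizes perimeter in $U=(-\frac12,\frac12)^{d+1}$ and lies there between $\Pi_{-\vartheta}$ and $\Pi_\vartheta$, with $\vartheta\le\vartheta_0$, then its boundary above $B_{1/4}$ is the graph of a function with Lipschitz constant $C\vartheta$.

Suppose that the claim fails along a sequence $\kappa\to0$. Move one of two offending points of $\Sigma$ to the origin and rescale by $Mr$. In $U$ the wall then lies in $\{|z|\le\vartheta\}$. By Lemma \ref{l2} the perimeters are bounded, so a subsequence of the sets converges in $L^1(U)$ to some $E_\infty$. After passing to a further subsequence, the traces converge on the boundary of almost every smaller concentric cube $U'$.

Let $F$ be polyhedral. Apply Lemma \ref{l2} in $U'$, with $\Gamma$ consisting of $\partial U'$, $\partial F\cap U'$ and finitely many connecting segments. Before rescaling, $\#\Gamma\le C_F(Mr)^d$. In the limit we obtain
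$$
P(E_\infty;U')\le P(F;U')+\int_{\partial U'}|\chi_{E_\infty}-\chi_F| .
$$
By strict approximation this holds for all $F$. So $E_\infty$ minimizes perimeter in $U$, and its boundary above $B_{2/M}$ lies within $C\vartheta/M$ of some height $z_1$.

Consider a point above $B_{1/M}$ with $|z|\le\vartheta$ and $|z-z_1|\ge(C+1)\vartheta/M$. The cube of half-side $\frac{\vartheta}{2M}$ about it lies in one phase of $E_\infty$. By $L^1$-convergence and Lemma \ref{l3}, eventually no such point belongs to the wall. This is a contradiction if $C_1=2(C+1)$.

\medskip
{\bf Proof of Lemma \ref{l5}}. Let $Z=B(x_0,\rho)\times\R$. The map $\Phi$ preserves volume, maps $Z$ onto itself, and is the identity outside $Z$. Since $|D^jX|\lesssim t\rho^{-j}$ for $j\le2$, we have
\begin{equation}\label{flow}
|\Phi-\mathrm{id}|\lesssim t,\qquad|D\Phi-I-DX|\lesssim\frac{t^2}{\rho^2},\qquad|D^2\Phi|\lesssim\frac t{\rho^2}.
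\end{equation}
For small $\theta$, both $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz. By Lemma \ref{l4}(a), $(\Phi(E),\Phi(\Sigma))$ is a wall. The flux of $X$ through any wall is $\int s=0$, so $\Phi$ does not change the last term of (\ref{energy}). We write $\Phi\xi$ for the configuration $\{(\Phi(p_i),b_i)\}$.

In the first step we draw local bounds from (\ref{slab}). Let $\Sigma_Z$ be the part of $\Sigma$ within distance $5$ of $Z$. Cover it by boundedly many cubes $U=Q\times(z_0-\frac\rho8,z_0+\frac\rho8)$ with $\overline Q\subset B(x_0,2\rho)$. Lemma \ref{l2} with $F=\Pi_{z_0}$ gives
$$
P(E;U)-|Q|+c\kappa\,\#(\Sigma\cap U)\lesssim H\rho^{d-1}+\kappa\rho^d\lesssim\theta\rho^d .
$$
Let $n$ be the outer normal on the reduced boundary $\partial^*E$. Then $\int_{\partial^*E\cap U}n_z=|Q|$ and $|n-e_z|^2=2(1-n_z)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{local}
P(E;Z)\lesssim\rho^d,\qquad\int_{\partial^*E\cap Z}|n-e_z|\lesssim\sqrt\theta\rho^d,\qquad\kappa\,\#\Sigma_Z\lesssim\theta\rho^d .
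\end{equation}
Let $\nu$ be the number of impurities within distance $2$ of $\Sigma_Z$ or of $B(x_0,\rho+5)\times\{z_0\}$. Apply Lemma \ref{l1} to the latter set and to the connected sets $(\Sigma\cap\overline U)\cup\partial U$. This gives
\begin{equation}\label{count}
\eps\nu\lesssim\theta\rho^d .
\end{equation}

In the second step we estimate the strain. For $|z-z_0|\le\rho$,
$$
DX=\begin{pmatrix}-(z-z_0)\nabla^2s&-\nabla s\\[1mm]
\nabla s^T+\frac12(z-z_0)^2\,\nabla\Delta s^T&(z-z_0)\Delta s\end{pmatrix}.
$$
The terms of order $t/\rho$ are antisymmetric. On $\{|z-z_0|\le H+5\}$ we therefore have
\begin{equation}\label{strain}
|DX+DX^T|\lesssim\frac{tH}{\rho^2}.
\end{equation}
By (\ref{flow}) and (\ref{strain}), points $p,p'$ of this slab with $|p-p'|\le2$ satisfy
\begin{equation}\label{iso}
\big|\,|\Phi(p)-\Phi(p')|-|p-p'|\,\big|\lesssim\delta:=\frac{t(t+H)}{\rho^2}.
\end{equation}

In the third step we compare energies. The area Jacobian of $\Phi$ is $|D\Phi^{-T}n|=1-n\cdot DXn+O(t^2/\rho^2)$. By (\ref{strain}), on $\partial^*E\cap Z$,
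$$
n\cdot DXn=(z-z_0)\,\Delta s\;n_z+O\Big(\frac{tH}{\rho^2}|n-e_z|\Big).
$$
Integration along vertical lines shows that $\int_{\partial^*E}(z-z_0)\,\Delta s\;n_z=\int u\,\Delta s$. Hence (\ref{local}) yields
\begin{equation}\label{area}
P(\Phi(E))\le P(E)-\int u\,\Delta s+C\rho^{d-2}t(t+\sqrt\theta H).
\end{equation}
Changing variables by $\Phi$ in the definition of $N$, and using (\ref{iso}) and (\ref{local}), we get
\begin{equation}\label{thick}
\kappa N(\Phi(\Sigma))-\kappa N(\Sigma)\lesssim\kappa\,\delta\,\#\Sigma_Z\lesssim\theta\rho^d\delta .
\end{equation}
For the field energy, note that
$$
(\varphi*\chi_{\Phi(E)})(\Phi(p))-(\varphi*\chi_E)(p)
=\int_E\big[\varphi(\Phi(p)-\Phi(p'))-\varphi(p-p')\big]\,dp' .
$$
Both terms in the bracket are probability densities in $p'$, supported in $|p'-p|\le2$. So the difference vanishes if $p$ is at distance more than $2$ from $\Sigma$. It also vanishes if $p$ is at distance more than $2$ from $Z$. Otherwise it is $O(\delta)$ by (\ref{iso}), because $\varphi$ is radial. The same holds with $\Pi_{z_0}$ in place of $E$. By (\ref{count}),
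\begin{equation}\label{field}
\Big|\int f_{\Phi\xi}\,(\chi_{\Phi(E)}-\chi_{\Phi(\Pi_{z_0})})-\int f_\xi\,(\chi_E-\chi_{\Pi_{z_0}})\Big|
\lesssim\eps\nu\delta\lesssim\theta\rho^d\delta .
\end{equation}

In the last step we return from $\Phi\xi$ to $\xi$. Define
$$
G(\xi)=\inf\cE_\xi(E',\Sigma')-\int f_\xi\,(\chi_{\Phi(\Pi_{z_0})}-\chi_{\Pi_0}),
$$
where the infimum runs over all walls for which $\Phi^{-1}(\Sigma')$ satisfies (\ref{slab}). This class is non-empty and does not depend on $\xi$. For each of its members, $E'$ agrees with $\Phi(\Pi_{z_0})$ above $B(x_0,2\rho)$ outside $\Phi(\{|z-z_0|\le H\})$. Adding an impurity in $Z$ thus changes $G$ by at most $\eps$, and only if it lies in a fixed set of volume $\lesssim\rho^dH$.

Condition on the impurities outside $Z$. Then $\xi$ and $\Phi\xi$ have the same conditional law, because $\Phi$ preserves volume. By (\ref{conc}), outside an event of probability $L^{-20}$,
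\begin{equation}\label{fluct}
|G(\xi)-G(\Phi\xi)|\lesssim\eps(\rho^dH\ln L)^{1/2},\qquad|Y|\lesssim\eps(\rho^dt\ln L)^{1/2}.
\end{equation}
For the second bound we used that $Y$ has mean zero and depends only on a region of volume $\lesssim\rho^dt$. There are at most $CL^{d+4}$ data, so (\ref{fluct}) holds for all of them with the required probability.

Put $\cE^0=\cE_\xi(E,\Sigma)-\int f_\xi(\chi_{\Pi_{z_0}}-\chi_{\Pi_0})$. Since $(E,\Sigma)$ is a ground state,
$$
G(\xi)\ge\cE^0-Y .
$$
Using $(\Phi(E),\Phi(\Sigma))$ as a competitor, we get from (\ref{area})--(\ref{field})
$$
G(\Phi\xi)\le\cE^0-\int u\,\Delta s+C\rho^{d-2}t(t+\sqrt\theta H).
$$
These two inequalities and (\ref{fluct}) give (\ref{key}).

\medskip
{\bf Proof of Lemma \ref{l6}}. For dyadic $\rho<L$ let $u_\rho=K_\rho*u$, and let $u_L$ be the mean of $u$. Put $w_\rho=u_{\rho/2}-u_\rho$. We claim that for dyadic $\rho\in[r_*,L]$,
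\begin{equation}\label{band}
\sup|w_\rho|+\rho\,\sup|\nabla w_\rho|\lesssim\sqrt\theta\,\big(\omega(\rho)+h(\rho)\big).
\end{equation}
Let $x_0$ be a lattice point, and let $z_0$ be the integer part of the height of a point of $\Sigma$ above $x_0$. Choose
$$
H=\lceil2\omega(\rho)+h(\rho)\rceil+1,\qquad t=\lceil\sqrt\theta H\rceil .
$$
Then $t\le H\le4\theta\rho$, and (\ref{slab}) holds. By the definition of $h$,
$$
\eps(\rho^dH\ln L)^{1/2}=\theta\rho^{d-2}\big(h(\rho)^3H\big)^{1/2}\le\rho^{d-2}\,t\,\sqrt\theta H .
$$
Lemma \ref{l5} therefore gives $\int u\,\Delta s\lesssim\rho^{d-2}t\sqrt\theta H$ for every profile. We use the profiles derived from $\sigma_1$ if $\rho<L$, and from $\sigma_2$ if $\rho=L$. For these, $\int u\,\Delta s$ runs through the values $\pm t\rho^{d-2}w_\rho(x_0)$ and $\pm t\rho^{d-1}\partial_jw_\rho(x_0)$. This proves (\ref{band}) at lattice points. It extends to all points because $|\nabla^jw_\rho|\lesssim\omega(\rho)\rho^{-j}$ for $j=1,2$, and $\rho^{-1}\le\sqrt\theta$.

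Every $(x,z)\in\Sigma$ satisfies $|z-u_{r_*}(x)|\lesssim\omega(r_*)\le\theta r_*$. Moreover, $u_{r_*}=u_L+\sum_{r_*<\rho\le L}w_\rho$. For dyadic $r\in[r_*,L]$, estimate (\ref{band}) thus yields
$$
\omega(r)\lesssim\theta r_*+\sqrt\theta\sum_{r_*<\rho\le L}\min\Big\{1,\frac r\rho\Big\}\big(\omega(\rho)+h(\rho)\big).
$$
The function $g(r)=\theta r_*^{3/4}r^{1/4}+h(r)$ is a sum of two powers with exponents in $(0,1)$. Hence $\sum_\rho\min\{1,\frac r\rho\}\,g(\rho)\lesssim g(r)$. The maximum $\Lambda$ of $\omega/g$ over the dyadic numbers in $[r_*,L]$ therefore satisfies
$$
\Lambda\le C+C\sqrt\theta\,(\Lambda+1).
$$
We fix $\theta$ so small that $C\sqrt\theta\le\frac12$. Then $\Lambda\lesssim1$. Other values of $r$ follow by monotonicity.

\medskip
{\bf Proof of Proposition \ref{main}}. We begin with the upper bound. Let $M\ge8$ be a constant to be chosen, and apply Lemma \ref{l4}(a) with $\eta=\frac\theta{8M}$. Then $\omega(\rho)\le\theta\rho$ for all $\rho\ge\frac L{4M}$. Let $r_*\ge\lambda^4$ be the smallest dyadic number that satisfies the hypothesis of Lemma \ref{l6}. We claim that
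\begin{equation}\label{rstar}
r_*<2\lambda^4 .
\end{equation}
Otherwise $r=r_*/2\ge\lambda^4$ satisfies $\omega(r)>\theta r$, and hence $r<\frac L{4M}$. Lemma \ref{l6} gives, for large $L$,
$$
\omega(Mr)\le\vartheta Mr\quad\mbox{with}\quad\vartheta=C\theta M^{-3/4}.
$$
Choose $M$ such that $\vartheta\le\min\{\vartheta_0,\theta/C_1\}$. Then choose $\kappa_0$ so small that Lemma \ref{l4} applies with these values of $\eta,M,\vartheta$. Part (b) gives $\omega(r)\le\theta r$, a contradiction.

By (\ref{rstar}) and Lemma \ref{l6},
$$
\mathrm{osc}(x,r)\le2\omega(r)\lesssim\lambda^3r^{1/4}+h(r)\lesssim h(r)
\quad\mbox{for }r\ge(\ln L)^{120},
$$
where we used $\frac{4-d}3\ge\frac13$. This is the upper bound in (\ref{law}). Also $\omega(0)\le\theta r_*\le\lambda^4$, which is the last assertion of the proposition.

We turn to the lower bound. Let $x$ be a lattice point, and let $r$ and $z_0$ be integers with $\frac18(\ln L)^{120}\le r\le\frac L4$ and $|z_0|\le\frac L2$. For a small constant $c_1$, put
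$$
\rho=\Big\lfloor\frac r{\ln L}\Big\rfloor,\qquad
t=\big\lfloor c_1(\eps^2\rho^{4-d})^{1/3}\big\rfloor,\qquad
H=\Big\lfloor\frac t{(\ln L)^2}\Big\rfloor .
$$
For large $L$ these are admissible in a datum, and $H$ is large. Fix $\gtrsim(\ln L)^2$ lattice points $x_j$ such that the balls $B(x_j,2\rho)$ are disjoint and contained in $B(x,r)$. Consider the data with these centers and the profile $\sigma_3$.

The corresponding variables have the form $Y_j=\eps\sum_ib_i\psi_j(p_i)$, with deterministic functions $|\psi_j|\le1$ of disjoint supports. They are therefore independent. Above $B(x_j,\rho/8)$ the map $\Phi$ is the vertical translation by $t$, so $\int\psi_j^2\gtrsim t\rho^d$. The characteristic function of $Y_j/\eps$ is $\tau\mapsto\exp\int(\cos(\tau\psi_j)-1)$. Hence $Y_j/(\eps\|\psi_j\|_{L^2})$ tends in law to a standard Gaussian as $L\to\infty$, uniformly in the parameters. In particular,
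\begin{equation}\label{gain}
Y_j\le-c\,\eps\,(t\rho^d)^{1/2}
\end{equation}
has probability at least $\frac14$, with $c$ independent of $c_1$. The probability that (\ref{gain}) fails for all $j$ is at most $e^{-c(\ln L)^2}$. Outside an event of probability $L^{-2}$, every choice of $x,r,z_0$ thus has an index $j$ satisfying (\ref{gain}).

Suppose now that $\mathrm{osc}(x,r)\le H-1$. Then there is an integer $z_0$ for which (\ref{slab}) holds at all centers $x_j$. Take $j$ with (\ref{gain}). Since $|\int u\,\Delta s|=|\int(u-z_0)\Delta s|\lesssim tH\rho^{d-2}$, inequality (\ref{key}) yields
$$
\eps(t\rho^d)^{1/2}\lesssim t^2\rho^{d-2}+\eps(\rho^dH\ln L)^{1/2}
\le\big(c_1^{3/2}+(\ln L)^{-1/2}\big)\,\eps(t\rho^d)^{1/2}.
$$
This is impossible for small $c_1$ and large $L$. Since $\frac{4-d}3\le\frac23$, we conclude that
$$
\mathrm{osc}(x,r)>H-1\gtrsim\eps^{2/3}\,r^{(4-d)/3}\,(\ln L)^{-8/3}.
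$$
Every ball in the proposition contains a ball of this kind with comparable radius. This gives the lower bound in (\ref{law}) for large $L$. The three exceptional events have total probability at most $3L^{-2}\le L^{-1}$.

\end{document}
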